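\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\def \R{\mathbb R}
\def \B{\mathbb B}
\def \Z{\mathbb Z}
\def \e{\varepsilon}
\newcommand \vol[2][n-1]{\left|#2\right|_{#1}}
\newcommand \dist{\operatorname{dist}}
\newcommand \id{\operatorname{id}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\title[Bodies not determined by their non-central sections]{On convex bodies that are not determined by their non-central sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Barker--Larman problem has a negative answer in every dimension $n\geq2$. For $n\geq 3$ we construct a symmetric convex body of revolution with analytic boundary, which is not a ball, and whose sections by the hyperplanes tangent to the unit ball all have the same area $A$. In $\R^4$ the values of $A$ for which such a body exists have positive measure in every interval. On the other hand, for all $A\in(0,T)$ outside a set of measure $O(T^{1/3})$, the ball is the only body of revolution in $\R^4$ with this property, symmetric or not. In the plane we construct two non-congruent convex bodies whose chords tangent to the unit disc have equal lengths.
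\end{abstract}

\maketitle

\section{Introduction and main theorems}

Geometric tomography studies which measurements of sections or projections are enough to identify a convex body (see \cite{gardner}). The following question is due to Barker and Larman \cite{BL}.

Suppose that the centered unit ball $\B_n$ lies in the interior of two convex bodies $C_1,C_2\subseteq\R^n$, and that
\begin{equation}\label{eq_equal}
\vol{C_1\cap H}=\vol{C_2\cap H}\quad\text{for all hyperplanes $H$ tangent to $\B_n$.}
\end{equation}
Must the two bodies coincide?

We say that $C$ has \emph{constant sections of area $A$} if $\B_n$ lies in its interior and $\vol{C\cap H}=A$ for all these hyperplanes. When $C_2$ is a centered ball, the question is whether constant sections characterize the ball.

Santal\'o \cite{santalo} showed that they do in the plane. Yaskin and Yaskina \cite{YY} obtained the same conclusion in $\R^3$ for bodies having the same volume as the corresponding ball. Uniqueness is also known for pairs of polytopes \cite{yaskin}, and for several variants with more data \cite{BL,YZ}.

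Two recent papers are closest to ours. Haddad and Ryabogin \cite{HR} proved that a symmetric body of revolution in $\R^4$ with constant sections of area $A$ is a ball when $A$ belongs to a set $\mathbb A$ of positive Hausdorff dimension, defined by arithmetic conditions. They asked whether $\mathbb A$ has positive measure. In the opposite direction, Haddad \cite{H} found a formal power series of non-spherical solutions in $\R^4$, branching from the ball of radius $2$. Its truncations have sections that are constant up to an error of any prescribed order. The existence of an exact solution was left open.

Our main result provides exact solutions in all dimensions not covered by Santal\'o's theorem.

\begin{theorem}\label{thm_main}
For every $n\geq3$ there is an origin-symmetric convex body of revolution $C\subseteq\R^n$ which has constant sections and is not a Euclidean ball. Its boundary is real analytic with positive curvature, and $C$ can be taken arbitrarily close to $\sqrt n\,\B_n$.
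\end{theorem}

In dimension $4$ we can say much more about the role of $A$. Let $\mathbb U$ be the set of $A>0$ for which the centered ball is the only convex body in $\R^4$ that has constant sections of area $A$ and is a body of revolution about a line through the origin. No central symmetry is assumed here.

\begin{theorem}\label{thm_four}
Let $n=4$, $r=(\frac{3A}{4\pi})^{1/3}$ and $\gamma=\frac1\pi\arctan r$.
\begin{enumerate}[label=(\alph*)]
\item If $\gamma$ is irrational and
\begin{equation}\label{eq_dioph}
\Big|\gamma-\frac pq\Big|>\frac{110}{r q^3}\quad\text{for all $p\in\Z$ and all odd $q\geq1$,}
\end{equation}
then $A\in\mathbb U$. These conditions hold for all $A\in(0,T)$ outside a set of measure $O(T^{1/3})$.
\item Every open interval in $(0,\infty)$ contains a set of positive measure of values $A\notin\mathbb U$. For these values there is an origin-symmetric analytic body of revolution with constant sections of area $A$ which is not a ball.
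\end{enumerate}
\end{theorem}

Thus the conclusion of \cite[Theorem 1]{HR} holds without symmetry on a set of density one, but it does not hold for almost every $A$ in any interval. This is a nonlinear counterpart of Ungar's ``freak theorem'' \cite{ungar}, an analogy suggested in \cite{HR}. Condition \eqref{eq_dioph} forces $A$ to be large, so it does not cover the small values treated in \cite{HR}.

In the plane a counterexample cannot involve a centered disc, but one still exists.

\begin{theorem}\label{thm_plane}
There are two non-congruent origin-symmetric convex bodies in $\R^2$ which contain $\B_2$ in their interiors and satisfy \eqref{eq_equal}.
\end{theorem}

In Section \ref{sec_area} we solve the area equation in formal power series, extending the construction of \cite{H} to all dimensions and to a dense set of radii in $\R^4$. We do not prove that these series converge. Their truncations serve only as initial data for Newton's method, a strategy used for water waves in \cite{IPT}.

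In Section \ref{sec_rotation} we choose coordinates in which following the tangent chords is a rigid rotation. In them the linearized equation is a spherical mean plus a term that is one order smoother. In Section \ref{sec_arithmetic} we select angles of rotation for which this operator can be inverted. In Section \ref{sec_newton} we prove Theorems \ref{thm_main} and \ref{thm_four}(b).

Sections \ref{sec_unique} and \ref{sec_plane} contain the proofs of Theorems \ref{thm_four}(a) and \ref{thm_plane}, and each can be read on its own.

\section{The area equation near a ball}\label{sec_area}

We begin with notation. In Sections \ref{sec_area}--\ref{sec_newton} we take $n\geq3$ and $\nu=(n-2)/2$. The volume of $\B_k$ is $\omega_k$. Let $P_k$ be the Gegenbauer polynomial of index $\nu$ with $P_k(1)=1$, and let $[f]_k$ be the coefficient of $P_k$ in the expansion of $f$. The spherical mean is
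\begin{equation}\label{eq_mean}
M_\alpha f(\sigma)=c_\nu\int_{-1}^1f(\tau)(1-t^2)^{\nu-1}dt,\qquad \tau=\sigma\cos\alpha+t\sqrt{1-\sigma^2}\sin\alpha,
\end{equation}
normalized by $M_\alpha1=1$. Gegenbauer's product formula \cite[\S18.17(ii)]{DLMF} states that
\[M_\alpha P_k=P_k(\cos\alpha)P_k.\]
We fix $\alpha_0\in(0,\pi/2)$ and put
\[R=1/\cos\alpha_0,\qquad\lambda_0=\tan^2\alpha_0,\qquad Z=\{k\text{ even}:P_k(\cos\alpha_0)=0\}.\]
The constants in $O(\cdot)$ and $\lesssim$ may depend on $n$ and $\alpha_0$.

\subsection{The area of a section}
Let $\psi$ be an even analytic function on $[-1.1R,1.1R]$ which is $C^2$-close to the constant $\lambda_0$. Then
\[C_\psi=\{z\in\R^n:|z_1|\leq1.1R,\ |z|^2\leq1+\psi(z_1)\}\]
is a symmetric convex body of revolution close to $R\B_n$, with analytic boundary of positive curvature.

Consider the hyperplane tangent to $\B_n$ at a point $\xi$ with $\xi_1=s$. Its points are $z=\xi+te+z'$, where $e\perp\xi$ is a unit vector with first coordinate $\sqrt{1-s^2}$ and $z'\perp\xi,e$. Hence the area of the section is
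\begin{equation}\label{eq_V}
V_\psi(s)=\omega_{n-2}\int\big(\psi(s+t\sqrt{1-s^2})-t^2\big)_+^\nu\,dt.
\end{equation}
Polar coordinates in the hyperplane show that this area, and the integral of any smooth function over the section, vary smoothly along smooth families of functions $\psi$.

The differential at a constant $\psi=\lambda=\tan^2\alpha$ is
\begin{equation}\label{eq_L}
L_\lambda f=\nu\omega_{n-2}c_\nu^{-1}\lambda^{\nu-1/2}M_\alpha\big(f(\cdot/\cos\alpha)\big).
\end{equation}
Let $I_f$ be the integral \eqref{eq_V} for $\psi=\lambda+\e\phi$, with the extra factor $f(s+t\sqrt{1-s^2})$. Then $\partial_\e I_f=\partial_\lambda I_{f\phi}$. Iterating this identity, we find that the Taylor series of $V_{\lambda+\phi}$ in $\phi$ is
\begin{equation}\label{eq_taylor}
V_\lambda+\sum_{j\geq1}\frac1{j!}\,\partial_\lambda^{j-1}L_\lambda(\phi^j).
\end{equation}
All the operators here preserve the even polynomials.

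Write $L$ and $L'$ for $L_\lambda$ and $\partial_\lambda L_\lambda$ at $\lambda_0$. On even polynomials, the kernel of $L$ is spanned by the $P_k(\cdot/R)$ with $k\in Z$, and its range is defined by the conditions $[f]_k=0$, $k\in Z$. Since the zeros of $P_k$ are simple, \eqref{eq_L} gives
\begin{equation}\label{eq_Lprime}
[L'f]_k=l_k\,[f(R\,\cdot)]_k\quad\text{with } l_k\neq0,\qquad k\in Z.
\end{equation}

\subsection{Formal solutions}

\begin{definition}\label{def_adm}
The angle $\alpha_0$ is admissible if there are $m\in Z$ and a polynomial $Y=a+bP_m$, $b\neq0$, such that:
\begin{enumerate}[label=(\alph*)]
\item $[Y^2]_k=0$ for all $k\in Z$;
\item for $k,l\in Z$, we have $[YP_k]_l\neq0$ if and only if $k=l$;
\item $\int_0^\pi Y(\cos v)\,dv\neq0$, and $\sin k\alpha_0\neq0$ for even $k$ with $0<k\leq m$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop_adm}
The angle $\arccos(1/\sqrt n)$ is admissible for every $n\geq3$. For $n=4$, so is every angle $\pi p/q\in(0,\pi/2)$ with $q$ odd.
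\end{proposition}
\begin{proof}
Let $\cos\alpha_0=1/\sqrt n$. Since $P_2$ is a multiple of $Q=n\tau^2-1$, we have $2\in Z$. Recall the recurrence
\[2(k+\nu)\tau P_k=(k+2\nu)P_{k+1}+kP_{k-1}.\]
Consecutive polynomials have no common zero, so $k$ and $k+2$ cannot both belong to $Z$. Applying the recurrence twice, we get for $k\geq2$
\[y_k:=[QP_k]_k=\nu-\frac{\nu(\nu^2-1)}{(k+\nu)^2-1}.\]
Thus $y_k$ lies between $y_2=4\nu/(\nu+3)$ and $\nu$, and both numbers exceed $y_2/2$.

Take $Y=Q-y_2/2$. Then $[Y^2]_2=[Q^2]_2-y_2[Q]_2=0$ and $4\notin Z$, which gives (a). The product $YP_k$ involves only $P_{k-2},P_k,P_{k+2}$, and $[YP_k]_k=y_k-y_2/2>0$, which gives (b). The mean of $Y(\cos v)$ is $\nu-y_2/2>0$ and $\sin2\alpha_0\ne0$, which gives (c).

Now let $n=4$ and $\alpha_0=\pi p/q$ in lowest terms. Here $P_k$ is a multiple of $U_k(\cos v)=\sin((k+1)v)/\sin v$, so $Z=\{q-1,3q-1,5q-1,\dots\}$. Take $m=q-1$ and $Y=2U_m-1$. Properties (a) and (b) follow from
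\[U_mU_k=U_{k-m}+U_{k-m+2}+\dots+U_{k+m},\qquad k\geq m.\]
The mean of $Y(\cos v)$ is $1$, and $\sin k\alpha_0\neq0$ for $0<k<q$.
\end{proof}

From now on $\alpha_0$ is admissible.

\begin{proposition}\label{prop_formal}
There is a formal series $\psi_\e=\lambda_0+\sum_{j\geq1}\e^j\phi_j$, where the $\phi_j$ are even polynomials and $\phi_1=Y(\cdot/R)$, such that the formal series $V_{\psi_\e}(s)$ does not depend on $s$.
\end{proposition}
\begin{proof}
By \eqref{eq_taylor}, the coefficient of $\e$ is the constant $L\phi_1$. The coefficient of $\e^2$ is $L\phi_2+\frac12L'(\phi_1^2)$. It vanishes for a suitable $\phi_2$, by \eqref{eq_Lprime} and Definition \ref{def_adm}(a).

For $j\geq3$ the coefficient of $\e^j$ is
\[L\phi_j+L'(\phi_1\phi_{j-1})+r_j,\]
where $r_j$ is an even polynomial determined by $\phi_1,\dots,\phi_{j-2}$. Adding an element of $\ker L$ to $\phi_{j-1}$ does not change the previous coefficients. By \eqref{eq_Lprime} and Definition \ref{def_adm}(b), we can choose this element so that $L'(\phi_1\phi_{j-1})+r_j$ lies in the range of $L$. We then choose $\phi_j$ to cancel it.
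\end{proof}

\section{Reduction to a rigid rotation}\label{sec_rotation}

\subsection{Parametrization by tangent lines}
For $f(u)=\sum\hat f_ke^{iku}$ and $1\leq\rho\leq3$ we use the algebra norms
\[|f|_\rho=\sup_{|\operatorname{Im}u|<\rho}|f(u)|,\qquad\|f\|_{\rho,s}=\sum_k|\hat f_k|(1+|k|)^se^{\rho|k|},\qquad\|f\|_\rho=\|f\|_{\rho,n+20}.\]
Even functions of $u$ are identified with functions of $\sigma=\cos u$ on the solid ellipse $E_\rho=\{\cos u:|\operatorname{Im}u|<\rho\}$. By the maximum principle, $\|f\|_\rho$ also controls $n+20$ derivatives with respect to $\sigma$ on $E_\rho$. Our functions are real on the real axis, and all estimates are uniform in $\rho\in[1,3]$.

The unknowns will be a real number $\alpha$ and a function $h$ such that $h-\id$ is odd and $\pi$-periodic. We always assume that $|\alpha-\alpha_0|+\|h-\id\|_\rho$ is small. Put
\[h_\pm(v)=h(v\pm\alpha),\qquad\beta=\frac{h_+-h_-}2,\qquad\vartheta=\frac{h_++h_-}2,\qquad X=\frac{\cos\vartheta}{\cos\beta}.\]
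The lines tangent to the unit circle at $e^{ih_+}$ and $e^{ih_-}$ meet at $e^{i\vartheta}/\cos\beta$. We take this curve as the profile of our body. Passing from one tangent chord to the next is then conjugate, through $h$, to the rotation by $2\alpha$.

As functions of $\tau=\cos v$, the function $\beta$ is even and close to $\alpha_0$, while $X$ is odd and close to $R\tau$. So the body is $C_\psi$, where $\psi(X(\tau))=\tan^2\beta$. Define the odd function $S$ by $S(\cos u)=\cos h(u)$. It is close to the identity and maps $[-1,1]$ onto itself. The equation to be solved is
\[\mathcal V(\alpha,h):=V_\psi\circ S=A.\]

Substituting $x=s+t\sqrt{1-s^2}$ in \eqref{eq_V} gives
\begin{equation}\label{eq_VD}
V_\psi(s)=\frac{\omega_{n-2}}{(1-s^2)^{\nu+1/2}}\int_{D>0}D^\nu dx,\qquad D=(1-s^2)\psi(x)-(x-s)^2.
\end{equation}
At $x=X(\tau)$ one has $D=-(s-\cos h_+)(s-\cos h_-)/\cos^2\beta$. Write $\sigma_\pm=\cos(v\pm\alpha)$, and let $S[a,b]=\int_0^1S'(a+t(b-a))dt$ be the divided difference, which is defined for $a,b$ in the convex set $E_\rho$. For $s=S(\sigma)$ we obtain the factorization
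\begin{equation}\label{eq_factor}
D=D_0(\sigma,\tau)\,S'(\sigma)\,\mu(\tau)\,w(\sigma,\tau),
\end{equation}
where
\begin{gather*}
D_0=-(\sigma-\sigma_+)(\sigma-\sigma_-)=(1-\sigma^2)\sin^2\alpha-(\tau-\sigma\cos\alpha)^2,\\
\mu=\frac{S[\sigma_+,\sigma_-]}{\cos^2\beta},\qquad w=\frac{S[\sigma,\sigma_+]\,S[\sigma,\sigma_-]}{S'(\sigma)\,S[\sigma_+,\sigma_-]}.
\end{gather*}
These functions are even in $v$, so they are holomorphic in $(\sigma,\tau)\in E_\rho^2$. With $\tau$ as in \eqref{eq_mean} we have $D_0=(1-\sigma^2)(1-t^2)\sin^2\alpha$. Therefore
\begin{equation}\label{eq_calV}
\mathcal V(\alpha,h)(\sigma)=\omega_{n-2}J^{\nu+1/2}(S')^\nu\int_{-1}^1(\mu w)^\nu X'(\tau)(1-t^2)^\nu dt,
\end{equation}
where $J=\sin^2\alpha/(S[\sigma,1]S[\sigma,-1])$.

If $\sigma=\cos u\in E_\rho$, then $\tau$ runs over the segment joining the points $\cos(u\pm\alpha)$, which lies in $E_\rho$. All the factors in \eqref{eq_calV}, apart from $(1-t^2)^\nu$, are close to positive constants. Hence $\mathcal V(\alpha,h)$ is an even holomorphic function on $E_\rho$. Differentiating \eqref{eq_calV}, we see that $\mathcal V$ and $\partial_u\mathcal V$ have bounded first and second differentials in $(\alpha,h)$, from the norm $\|(\dot\alpha,\dot h)\|_\rho=|\dot\alpha|+\|\dot h\|_\rho$ to the norm $|\cdot|_\rho$.

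\subsection{The linearized equation}
Define
\[\mathcal Mf(\sigma)=c_\nu\int_{-1}^1w(\sigma,\tau)^{\nu-1}f(\tau)(1-t^2)^{\nu-1}dt,\]
with $\tau$ as in \eqref{eq_mean}. This operator preserves even functions.

\begin{proposition}\label{prop_diff}
For a variation $(\dot\alpha,\dot h)$ put $g=\dot h/h'$. The differential of $\mathcal V$ is $\mathcal D(\dot\alpha,\dot h)+g\,\partial_u\mathcal V$, where
\[\mathcal D(\dot\alpha,\dot h)=F_1\,\mathcal M\Big(F_2\cdot\big(2\dot\alpha+g(v+\alpha)-g(v-\alpha)\big)\Big),\]
and $F_1,F_2$ are even holomorphic functions on $E_\rho$, close to positive constants.
\end{proposition}
\begin{proof}
Since $\mathcal V=V_\psi(\cos h(u))$, the variation of the argument contributes $g\,\partial_u\mathcal V$. Let $\dot\psi$ be the variation of $\psi$ at fixed $x$. Differentiating \eqref{eq_VD} and using \eqref{eq_factor}, we get
\begin{equation}\label{eq_DV}
(dV_\psi\,\dot\psi)\circ S=F_1\,\mathcal M\big(\mu^{\nu-1}X'\cdot\dot\psi\circ X\big),\qquad F_1=\nu\omega_{n-2}c_\nu^{-1}J^{\nu-1/2}(S')^{\nu-1}.
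\end{equation}
For $\Psi=\tan^2\beta$ we have
\[X'\cdot\dot\psi\circ X=-\frac{\dot\Psi\,\partial_vX-\dot X\,\partial_v\Psi}{\sin v},\qquad d\Psi\wedge dX=-\frac{\sin\beta\sin\vartheta}{\cos^4\beta}\,dh_+\wedge dh_-.\]
The variation of $h_\pm$ is $h_\pm'\cdot(g(v\pm\alpha)\pm\dot\alpha)$. This proves the formula, with
\[F_2=\mu^{\nu-1}\frac{\sin\beta}{\cos^4\beta}\,\frac{\sin\vartheta}{\sin v}\,h_+'h_-'.\]
The quotient $\sin\vartheta/\sin v$ is holomorphic because $\vartheta(k\pi)=k\pi$, and it is close to $1$ by the maximum principle.
\end{proof}

The point of \eqref{eq_factor} is that $w$, as a function of three independent variables $(\sigma,\sigma_+,\sigma_-)\in E_\rho^3$, equals $1$ when $\sigma_+=\sigma$ or $\sigma_-=\sigma$. Consequently $w^{\nu-1}=1+D_0W$, where
\begin{equation}\label{eq_W}
W=-\int_0^1\!\!\int_0^1\big(\partial_{\sigma_+}\partial_{\sigma_-}w^{\nu-1}\big)\big(\sigma,\sigma+a(\sigma_+-\sigma),\sigma+b(\sigma_--\sigma)\big)\,da\,db.
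\end{equation}
This is again a holomorphic function of $(\sigma,\tau)\in E_\rho^2$. We conclude that
\begin{equation}\label{eq_B}
\mathcal M=M_\alpha+B,\qquad Bf=c_\nu(1-\sigma^2)\sin^2\alpha\int_{-1}^1W(\sigma,\tau)f(\tau)(1-t^2)^\nu dt.
\end{equation}
For $n=4$ we have $B=0$.

\subsection{Approximate solutions}

\begin{proposition}\label{prop_approx}
There are polynomials in $\e$, denoted $A^\e=V_{\lambda_0}+O(\e)$ and $h^\e=\id+O(\e)$, such that the coefficients of $h^\e-\id$ are odd $\pi$-periodic trigonometric polynomials, and $E^\e=\mathcal V(\alpha_0+\e,h^\e)-A^\e$ satisfies
\[|E^\e|_3+|\partial_uE^\e|_3=O(\e^{11}),\qquad|\partial_\e E^\e|_3=O(\e^{10}).\]
After multiplying $Y$ by a non-zero constant, the function $\psi$ associated with $(\alpha_0+\e,h^\e)$ is $\lambda_0+\e Y(\cdot/R)+O(\e^2)$.
\end{proposition}
\begin{proof}
Take $\psi_\e$ from Proposition \ref{prop_formal}. The equation $\tan^2\beta=\psi_\e(\cos\vartheta/\cos\beta)$ is formally equivalent to
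\begin{equation}\label{eq_polar}
\beta-\alpha_0-\sum_{j\geq1}\e^jb_j(\vartheta)=0,
\end{equation}
where the $b_j$ are even $\pi$-periodic trigonometric polynomials and $b_1$ is a non-zero multiple of $Y(\cos\vartheta)$. By Definition \ref{def_adm}(c) we can normalize $Y$ so that $b_1$ has mean $1$.

We solve \eqref{eq_polar} for formal series $\alpha,h$, starting from $\alpha_0,\id$. Suppose that its left-hand side is $\e^j\sum_k c_k\cos kv+O(\e^{j+1})$, a finite sum over even $k\geq0$. Replace $\alpha$ and $h$ by
\[\tilde\alpha=\alpha-\e^jc_0,\qquad\tilde h=h\circ(\id+g),\qquad g(v)=-\e^j\sum_{k>0}c_k\frac{\sin kv}{\sin k\tilde\alpha}.\]
For $j=1$ we get $\tilde\alpha=\alpha_0+\e$, and $g=O(\e)$ by Definition \ref{def_adm}(c). For $j\geq2$ we have $\tilde\alpha=\alpha_0+\e+O(\e^2)$, so $\sin k\tilde\alpha$ vanishes at most to first order in $\e$, and $g=O(\e^{j-1})$. In both cases
\[\tilde h(v\pm\tilde\alpha)=h\Big(\tilde v\pm\big(\alpha-\e^j\textstyle\sum_kc_k\cos kv\big)\Big),\]
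where $\tilde v=v+\frac12(g(v+\tilde\alpha)+g(v-\tilde\alpha))=v+O(\e)$. Since $h'=1+O(\e)$, the new left-hand side of \eqref{eq_polar} is $O(\e^{j+1})$.

This gives a formal solution. Take $\alpha-\alpha_0$ as the new parameter $\e$, and truncate the series for $h$ and for the area after the term $\e^{10}$. The Taylor coefficients of $E^\e$ up to this order vanish on $[-1,1]$. As $h^\e$ is entire, \eqref{eq_calV} shows that $E^\e(\sigma)$ is jointly holomorphic near $\{0\}\times\overline{E_3}$. The estimates follow.
\end{proof}

\section{Arithmetic conditions on the angle of rotation}\label{sec_arithmetic}

In this section $\e>0$ is small, and
\begin{equation}\label{eq_near}
\alpha=\alpha_0+\e,\qquad\|h-h^\e\|_\rho\leq\e^6.
\end{equation}

\subsection{Estimates in the Gegenbauer basis}
We use two classical facts. The first is Darboux's formula \cite[Theorem 8.21.8 and (8.8.1)]{szego}. Uniformly on compact subsets of $(0,\pi)$,
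\begin{equation}\label{eq_darboux}
P_k(\cos\alpha)=\frac{a_k}{\sin^\nu\alpha}\Big(\cos\big((k+\nu)\alpha-\tfrac{\nu\pi}2\big)+e_k(\alpha)\Big),
\end{equation}
where $a_k\asymp k^{-\nu}$, $e_k=O(1/k)$ and $e_k'=O(1)$. Hence, for large $k$ and in a fixed neighborhood of $\alpha_0$, the zeros $\alpha_{k,j}$ of $P_k(\cos\alpha)$ satisfy
\begin{equation}\label{eq_zeros}
\frac{\alpha_{k,j}}\pi=\frac{4j+n}{4k+2n-4}+O(k^{-2}),\qquad|P_k(\cos\alpha)|\gtrsim k^{1-\nu}\min_j|\alpha-\alpha_{k,j}|.
\end{equation}

The second is the connection formula \cite[(18.18.16)]{DLMF}. Let $p_k^a$ be the Gegenbauer polynomial of index $a\geq0$ with leading coefficient $2^k$. In the limiting case $a=0$ we have $p_k^0=2T_k$ for $k\geq1$, where $T_k(\cos u)=\cos ku$. In terms of rising factorials,
\[p_k^a=\sum_{0\leq j\leq k/2}\frac{(a-b)_j}{j!}\cdot\frac{(k-j+1)_j\,(k-2j+1)_j}{(k-j+a)_j\,(k-2j+1+b)_j}\;p^b_{k-2j}.\]
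The first fraction grows at most polynomially in $j$, and the second is at most $2$. So the coefficients are summable against $e^{-2j\rho}$, uniformly in $k$. Applying this in both directions gives, for fixed $a,s\geq0$,
\begin{equation}\label{eq_equiv}
\Big\|\sum_kf_kp_k^a\Big\|_{\rho,s}\asymp\sum_k|f_k|(1+k)^se^{\rho k}.
\end{equation}
Let $\mathcal X$ and $\mathcal Y$ be the spaces of even functions normed by the right-hand side of \eqref{eq_equiv}, with $a=\nu$ and with $s=0$ and $s=\nu+1$ respectively.

\begin{lemma}\label{lem_B}
There are constants $b_*,d_*>0$ and numbers $d_k$, $k\in Z$, such that under \eqref{eq_near}:
\begin{enumerate}[label=(\alph*)]
\item $\|B\|_{\mathcal X\to\mathcal Y}\leq b_*\e$;
\item $[\mathcal MP_k]_l=\e d_k\delta_{kl}+O_{k,l}(\e^2)$ for $k,l\in Z$, and $|d_k|\geq d_*(1+k)^{-\nu-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq_W}, the derivatives of $W(\cos u,\cos v)$ up to order $n+10$ are $O(\e)$ on the product of the two strips. Therefore $W=\sum W_{ij}T_i(\sigma)T_j(\tau)$ with
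\[\sum|W_{ij}|(1+i)^{\nu+1}e^{\rho(i+j)}=O(\e).\]
By \eqref{eq_B}, $Bf$ is a bounded multiple of $(1-\sigma^2)\sum W_{ij}T_i\,\widetilde M_\alpha(T_jf)$, where $\widetilde M_\alpha$ is the mean \eqref{eq_mean} of index $\nu+1$. The eigenvalues of $\widetilde M_\alpha$ are $O((1+k)^{-\nu-1})$, by \eqref{eq_darboux} for that index. By \eqref{eq_equiv} it is bounded from $\|\cdot\|_{\rho,0}$ to $\|\cdot\|_{\rho,\nu+1}$. Both are algebra norms, so (a) follows.

For (b) we may take $h=h^\e$, since this changes each coefficient by $O_{k,l}(\e^6)$. Apply \eqref{eq_DV} to $\dot\psi=P_k(\cdot/R)\in\ker L$. By \eqref{eq_taylor}, the left-hand side is $\e L'(\phi_1\dot\psi)+O(\e^2)$. Expand $\mathcal MP_k=\e m_k+O(\e^2)$. The right-hand side is then
\[c\,\e\,(m_k+M_{\alpha_0}f)+O(\e^2)\]
for a constant $c>0$ and an analytic function $f$. For $l\in Z$ we have $[M_{\alpha_0}f]_l=0$, so by \eqref{eq_Lprime} the number $[m_k]_l$ is a non-zero multiple of $[YP_k]_l$. This gives the expansion in (b), with all $d_k\neq0$. Finally, by (a),
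\[\big|d_k-\partial_\alpha P_k(\cos\alpha)|_{\alpha=\alpha_0}\big|\leq b_*(1+k)^{-\nu-1}.\]
So $|d_k|\gtrsim k^{1-\nu}$ for large $k\in Z$, by \eqref{eq_darboux}.
\end{proof}

\subsection{Choice of the angle}
To dominate $B$, we must keep $\alpha$ at a distance of order $\e/k^2$ from the zeros \eqref{eq_zeros}. The lengths of the forbidden intervals have an infinite sum. We avoid them by a weight argument of the kind used in Schmidt games (compare the potential game of \cite{FSU}).

\begin{lemma}\label{lem_game}
For every $N\geq1$ there is $q_0$ such that the following holds for all small $\eta>0$. Attach to each pair of integers $(p,q)$ with $q\geq q_0$, not necessarily coprime, at most two intervals of length at most $N\eta/q^2$, contained in the $N/q^2$-neighborhood of $p/q$. Then these intervals do not cover any closed interval $I_0$ of length $\eta$.
\end{lemma}
\begin{proof}
Give each interval attached to $(p,q)$ the weight $(N\eta/q^2)^{3/4}$. Consider a rational number with reduced denominator $q_*$. The intervals attached to all its representations lie within $N/q_*^2$ of it. Their total weight is at most $6(N\eta/q_*^2)^{3/4}$.

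Let $\ell_i=256^{-i}\eta$. The \emph{generation} of this rational, and of its intervals, is the least $i\geq0$ with $q_*^2\leq1/\ell_i$. Distinct rationals of generation at most $i$ are at least $\ell_i$ apart. For a closed interval $I$ of length $\ell_i$, let $\Phi_i(I)$ be $\ell_i^{-3/4}$ times the total weight of the intervals of generation at most $i$ that meet $I$. We construct nested closed intervals $I_i$ of length $\ell_i$ with $\Phi_i(I_i)\leq1/100$.

For fixed $q\geq2N$, the fractions $p/q$ contributing to $\Phi_0(I_0)$ lie in an interval of length $\eta+2N/q^2$ and are at least $\max\{\eta,1/q\}$ apart. So there are at most three of them. For large $q_0$ we get
\[\Phi_0(I_0)\leq6N^{3/4}\sum_{q\geq q_0}q^{-3/2}\leq1/100.\]

Given $I_i$, divide it into $256$ equal closed parts. Since $1/100<256^{-3/4}=1/64$, every interval counted in $\Phi_i(I_i)$ is shorter than $\ell_{i+1}$ and meets at most two parts. For some part $I_{i+1}$, these intervals therefore contribute at most $\frac2{256}\cdot64\,\Phi_i(I_i)\leq1/200$ to $\Phi_{i+1}(I_{i+1})$. The contributing rationals of generation $i+1$ lie within $N\ell_i$ of $I_{i+1}$. There are at most $512N+2$ of them, and each contributes at most $6(256N\eta)^{3/4}$. For small $\eta$ their total is at most $1/200$, and the induction is complete.

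If the common point of the $I_i$ belonged to an attached interval, then $\Phi_i(I_i)$ would tend to infinity.
\end{proof}

Fix $\Gamma=\max\{2b_*,4b_*^2/d_*\}$. Given an integer $k_0$, we call $\e$ \emph{good} if $\alpha=\alpha_0+\e$ satisfies
\begin{equation}\label{eq_D1}
|\sin k\alpha|\geq\e^2k^{-2}\qquad(k\geq1)
\end{equation}
and, in case $n\neq4$, also
\begin{equation}\label{eq_D2}
|P_k(\cos\alpha)|\geq\Gamma\e(1+k)^{-\nu-1}\qquad(k\geq k_0).
\end{equation}

\begin{proposition}\label{prop_good}
For a suitable $k_0$ there are arbitrarily small good $\e>0$. If $n=4$, the good $\e\in[\eta,2\eta]$ form a compact set of positive measure for every small $\eta$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem_game} to $I_0=\alpha_0/\pi+[\eta,2\eta]$. Attach to $(p,q)$ the interval of radius $\eta/q^2$ about $p/q$. If $(p,q)=(4j+n,4k+2n-4)$ corresponds to a zero in \eqref{eq_zeros}, attach also the interval of radius $c\Gamma\eta/q^2$ about $\alpha_{k,j}/\pi$, where $c$ is a large constant. The hypotheses hold with $N$ independent of $\eta$.

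Let $\alpha/\pi\in I_0$ be an uncovered point. By \eqref{eq_zeros} it satisfies \eqref{eq_D2}, with $k_0$ independent of $\eta$. Also $|\sin k\alpha|\geq2\eta/k$ for $k\geq q_0$. For the finitely many $k<q_0$ we have $|\sin k\alpha|\geq\e/2$ when $\e$ is small. This gives \eqref{eq_D1}.

For the last claim, the set of $\e\in[\eta,2\eta]$ violating \eqref{eq_D1} has measure $\lesssim\sum_k(1+k\eta)\eta^2k^{-3}=O(\eta^2)$.
\end{proof}

\subsection{Inversion of the linearized operator}

\begin{proposition}\label{prop_inverse}
There is $\kappa=\kappa(n)\geq1$ with the following property. If $\e$ is small and good and \eqref{eq_near} holds, then $\mathcal D$ has a linear right inverse $\mathcal R$ on even functions, and
\[\|\mathcal Rf\|_{\rho-\delta}\lesssim\e^{-4}\delta^{-\kappa}|f|_\rho\qquad(1\leq\rho-\delta<\rho).\]
For $n=4$, $\mathcal R$ is also a left inverse.
\end{proposition}
\begin{proof}
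We first show that $\mathcal M$ has a right inverse with
\begin{equation}\label{eq_Minv}
\|\mathcal M^{-1}f\|_{\rho,0}\lesssim\e^{-2}\|f\|_{\rho,\nu+2}.
\end{equation}
For $n=4$ we have $\mathcal M=M_\alpha$, with eigenvalues $\frac{\sin(k+1)\alpha}{(k+1)\sin\alpha}$. So \eqref{eq_Minv} follows from \eqref{eq_D1} and \eqref{eq_equiv}.

For $n\neq4$, let $\Pi$ be the coordinate projection onto the $P_k$ with $k\in Z$ and $k<k_0$, and let $\Pi'=I-\Pi$. For small $\e$, the inequality in \eqref{eq_D2} holds for all even indices belonging to $\Pi'$. By Lemma \ref{lem_B}(a), the block $\Pi'\mathcal M\Pi'$ has the inverse
\[G=(I+M_\alpha^{-1}\Pi'B\Pi')^{-1}M_\alpha^{-1},\qquad\|G\|_{\Pi'\mathcal Y\to\Pi'\mathcal X}\leq\frac2{\Gamma\e}.\]
It remains to invert the finite matrix $\Pi\mathcal M\Pi-\Pi BG\Pi'B\Pi$. Its first term is $\e\operatorname{diag}(d_k)+O(\e^2)$, by Lemma \ref{lem_B}(b). Its second term has norm at most $2b_*^2\e/\Gamma\leq d_*\e/2$ from $\mathcal X$ to $\mathcal Y$. Hence it has an inverse of norm $O(1/\e)$. Block elimination gives a right inverse of $\mathcal M$ of norm $O(1/\e)$ from $\mathcal Y$ to $\mathcal X$, and \eqref{eq_Minv} follows. This inverse does not depend on $\rho$.

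Next, the operator $g\mapsto g(v+\alpha)-g(v-\alpha)$ sends $\sin kv$ to $2\sin k\alpha\cos kv$. By \eqref{eq_D1}, the map $(\dot\alpha,g)\mapsto2\dot\alpha+g(v+\alpha)-g(v-\alpha)$ can be inverted on even $\pi$-periodic functions, at the cost of a factor $\e^{-2}$ and two derivatives.

We compose these two inverses with division by $F_1,F_2$ and multiplication by $h'$. By Cauchy's estimates, the losses of derivatives and the changes of norm cost a fixed power of $1/\delta$. For $n=4$ each factor of $\mathcal D$ is injective, which gives the last claim.
\end{proof}

\section{Construction of the bodies with constant sections}\label{sec_newton}

We use Newton's method with an approximate inverse and a fixed rotation number, as is usual in KAM theory (see \cite{zehnder,LM}). Since $\alpha$ must stay good, we vary the area instead.

\begin{lemma}\label{lem_step}
In the setting of Proposition \ref{prop_inverse}, let $\rho\geq2$ and $0<\delta\leq1$. For every even $f$ there are $\dot h$ and $\dot A\in\R$ with
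\[\mathcal D(0,\dot h)-\dot A=f,\qquad\|\dot h\|_{\rho-\delta}+|\dot A|\lesssim\e^{-4}\delta^{-\kappa}|f|_\rho.\]
\end{lemma}
\begin{proof}
Let $\zeta=(1,\partial_\e h^\e)$ and $a=\partial_\e A^\e$. By Propositions \ref{prop_diff} and \ref{prop_approx}, $|\mathcal D\zeta-a|_\rho=O(\e^{10})$ when $h=h^\e$. Since $\mathcal D\zeta$ is Lipschitz in $h$, this norm is $O(\e^6)$ under \eqref{eq_near}.

Put $\zeta^*=\zeta-\mathcal R(\mathcal D\zeta-a)$. Then $\mathcal D\zeta^*=a$ and $\|\zeta^*\|_{\rho-\delta}\lesssim\delta^{-\kappa}$. Proposition \ref{prop_inverse} with $\delta=1$ shows that the first component of $\zeta^*$ is $1+O(\e^2)$, and that of $\mathcal Rf$ is $O(\e^{-4}|f|_\rho)$. So for some $t=O(\e^{-4}|f|_\rho)$ we have $\mathcal Rf-t\zeta^*=(0,\dot h)$. Take $\dot A=-ta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\alpha_0$ be admissible, let $\e$ be small and good, and let $\alpha=\alpha_0+\e$. Put $\rho_i=2+2^{-i}$, $h_0=h^\e$ and $A_0=A^\e$.

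Suppose that $h_i$ satisfies \eqref{eq_near} with $\rho=\rho_i$. Let $f_i=A_i-\mathcal V(\alpha,h_i)$ and $e_i=|f_i|_{\rho_i}$. Apply Lemma \ref{lem_step} to $f_i$ with $\delta=2^{-i-1}$, and set $h_{i+1}=h_i+\dot h$, $A_{i+1}=A_i+\dot A$. By Proposition \ref{prop_diff} and Taylor's formula,
\[e_{i+1}\lesssim|\dot h|_{\rho_{i+1}}|\partial_uf_i|_{\rho_{i+1}}+\|\dot h\|_{\rho_{i+1}}^2.\]
Hence $e_{i+1}\leq c\,\e^{-8}4^{\kappa i}e_i^2$, with $c$ independent of $i$ and $\e$.

The numbers $x_i=c\,\e^{-8}4^{\kappa(i+1)}e_i$ satisfy $x_{i+1}\leq x_i^2$, and $x_0=O(\e^3)$ by Proposition \ref{prop_approx}. The sum of the norms of the corrections is therefore $\lesssim\e^4\sum x_i=O(\e^7)$. So \eqref{eq_near} persists at every step, and the iteration converges to $h$ and $A$ with
\begin{equation}\label{eq_solution}
\mathcal V(\alpha_0+\e,h)=A,\qquad\|h-h^\e\|_2\leq\e^6.
\end{equation}

The corresponding body $C_\psi$ has constant sections of area $A$. It is origin-symmetric, and $\psi=\lambda_0+\e Y(\cdot/R)+O(\e^2)$ is not constant, so it is not a ball. By Proposition \ref{prop_adm} we may take $R=\sqrt n$.
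\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_four}(b)]
Let $n=4$, let $\alpha_0=\pi p/q$ with $q$ odd, and fix a small $\eta$. Let $\Sigma$ be the set of triples $(\e,h,A)$ satisfying \eqref{eq_solution} with $\e\in[\eta,2\eta]$ good. It is compact when $h$ is measured in $\|\cdot\|_{7/4}$. By the previous proof and Proposition \ref{prop_good}, its projection on the $\e$ axis has positive measure.

Take two points of $\Sigma$ and put $z=(\tilde\e-\e,\tilde h-h)$. At a solution, $\mathcal D$ is the exact differential of $\mathcal V$. Hence, by Taylor's formula and the Cauchy--Schwarz inequality,
\[|\mathcal Dz-(\tilde A-A)|_{3/2}\lesssim\|z\|_{3/2}^2\leq\|z\|_{5/4}\|z\|_{7/4}.\]
Applying the left inverse $\mathcal R$ we get
\[\|z\|_{5/4}\leq c_\eta\big(|\tilde A-A|+\|z\|_{5/4}\|z\|_{7/4}\big).\]
Cover $\Sigma$ by finitely many pieces of diameter less than $1/(2c_\eta)$. On each piece $|\tilde\e-\e|\leq2c_\eta|\tilde A-A|$, so $\e$ is a Lipschitz function of $A$. It follows that the projection of $\Sigma$ on the $A$ axis is a compact set of positive measure.

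This set lies within $O(\eta)$ of $\omega_3\tan^3(\pi p/q)$, and these numbers are dense in $(0,\infty)$.
\end{proof}

\section{Uniqueness for most values of the area}\label{sec_unique}

We follow the orbit introduced in \cite{HR}. The new observation is that the first time the orbit leaves the boundary already produces a very good rational approximation of $\gamma$.

Let $C\subseteq\R^4$ be a convex body of revolution about the first axis, with constant sections of area $A=\frac43\pi r^3$. Let $K=\{(x,y):x_-\leq x\leq x_+,\ |y|\leq f(x)\}$ be its profile, seen as a subset of the complex plane. In this section $\alpha=\pi\gamma$ and $R=1/\cos\alpha$.

The line tangent to $\B_2$ at $e^{i\theta}$ meets $K$ in the chord $\{e^{i\theta}(1+it):-a\leq t\leq b\}$, where $a,b>0$ depend on $\theta$. For $0<\theta<\pi$,
\[A\sin\theta=\pi\int_{x_-}^{x_+}\Big(f(x)^2-\Big(\frac{1-x\cos\theta}{\sin\theta}\Big)^2\Big)_+dx.\]
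The line meets $\partial K$ in only two points, so we may differentiate under the integral sign. Substituting $x=\cos\theta-t\sin\theta$, we obtain the chord equation of \cite{HR,H}:
\begin{equation}\label{eq_chord}
\int_{-a}^bt(\sin\theta+t\cos\theta)\,dt=\frac{A\cos\theta}{2\pi}=\int_{-r}^rt(\sin\theta+t\cos\theta)\,dt.
\end{equation}
By reflection in the axis and continuity, it holds for all $\theta$.

\begin{proof}[Proof of Theorem \ref{thm_four}(a)]
Condition \eqref{eq_dioph} with $p=0$, $q=1$ gives $r>220$. Put $u_j=Re^{ij\alpha}$ for odd $j$. The section of $C$ by $\{x=1\}$ is a ball of radius $r$, so $u_{\pm1}\in\partial K$. If all the $u_j$ lie in $\partial K$, then $K=R\B_2$ by density, and we are done.

Otherwise let $N\geq3$ be the least positive odd number with $u_N\notin\partial K$. By reflection, $u_j\in\partial K$ for $|j|<N$. For $\theta=(N-1)\alpha$ we have $a=r$ and $b\neq r$. Then \eqref{eq_chord} gives $\int_r^bt(\sin\theta+t\cos\theta)dt=0$. So the line crosses the axis at the parameter
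\[t_0=-\tan\theta=\frac23\,\frac{b^2+br+r^2}{b+r}>\frac23r,\]
which lies strictly between $r$ and $b$. Write $\arctan t_0=\alpha+\delta$. Then $|\delta|\leq1/r$, and $N\alpha+\delta=p\pi$ for an integer $p$.

The crossing point is $z=(-1)^p/\cos(\alpha+\delta)$. Let $X$ be the radial function of $K$ in the direction $(-1)^p$. If $r<t_0<b$, then $z\in K$ and $R<|z|\leq X$. If $b<t_0<r$, then $z\notin K$ and $X<|z|<R$. In both cases
\begin{equation}\label{eq_between}
|\cos\delta-r\sin\delta-1|=\big|R/|z|-1\big|\leq|R/X-1|.
\end{equation}

Let $q$ be the reduced denominator of $p/N$, which is odd. We claim that
\begin{equation}\label{eq_claim}
|\delta|\leq\frac{330}{rq^2}.
\end{equation}
This is clear for $q\leq18$, so assume $q>18$. For $0<k<N$, the point $u_{N-2k}\in\partial K$ has argument
\[p\pi-2\pi kp/N-(1-2k/N)\delta.\]
Choose $k_1,k_2\in(0,q)$ with $k_1p/N\equiv1/q$ and $k_2p/N\equiv2/q$ modulo $1$. The two corresponding points make angles at most $\Omega=4\pi/q+|\delta|<1$ with the ray through $z$. Since $k_1\neq k_2$, $k_1+k_2\neq N$ and $\gamma$ is irrational, these unsigned angles are distinct and non-zero. Call them $\varphi_1<\varphi_2$.

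As in \cite[Proposition 6]{HR}, convexity and the symmetry in the axis give
\[R\cos\varphi_1\leq X\leq R\,\frac{\cos\frac{\varphi_2-\varphi_1}2}{\cos\frac{\varphi_2+\varphi_1}2}.\]
Indeed, reflect the two points to the same side of the axis. The upper bound is where the line through them meets the ray, and a larger $X$ would put the first point in the interior of $K$. Thus $|R/X-1|\leq1/\cos\Omega-1\leq\Omega^2$, and \eqref{eq_between} yields
\[r|\sin\delta|\leq\Omega^2+\tfrac12\delta^2\leq32\pi^2q^{-2}+\tfrac52\delta^2.\]
As $|\delta|\leq1/r<1/220$, this proves \eqref{eq_claim}. But then $|\gamma-p/N|=|\delta|/(\pi N)<110/(rq^3)$, which contradicts \eqref{eq_dioph}.

It remains to measure the exceptional set. Let $r\in[\varrho,2\varrho]$ with $\varrho\geq1$, so that $\frac12-\gamma\asymp1/\varrho$. If \eqref{eq_dioph} fails for $p/q$, then $\frac1{2q}\leq|\frac pq-\frac12|\lesssim1/\varrho$. Hence $q\gtrsim\varrho$, and there are $O(q/\varrho)$ choices of $p$. The exceptional values of $\gamma$ have measure
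\[\lesssim\sum_{q\gtrsim\varrho}\varrho^{-2}q^{-2}\lesssim\varrho^{-3}.\]
Since $dA/d\gamma\asymp\varrho^4$, the exceptional values of $A$ have measure $O(\varrho)$. Summing over dyadic $\varrho\lesssim T^{1/3}$ finishes the proof.
\end{proof}

\section{The planar case}\label{sec_plane}

The two bodies will differ by four thin regions, which belong alternately to one and to the other. This resembles the switching constructions for parallel X-rays \cite{GM}. The notation of this section is independent of the previous ones. We work with $C^{1,1}$ functions and the norm $\|F\|=\|F\|_\infty+\|F'\|_\infty+\|F''\|_\infty$.

\subsection{Reduction to a functional equation}
Let
\[G_1(t)=8\big(\tan(\tfrac\pi4+\tfrac t{16})-1\big)=t+\tfrac1{16}t^2+O(t^3),\qquad G_2(t)=-G_1(-t).\]
Let $\mathcal E$ be the space of $C^{1,1}$ functions on $[0,\infty)$ that vanish at $0$ and are constant on $[3,\infty)$. For small $Q_1,Q_2\in\mathcal E$, put $p_i=\id+G_i^{-1}(Q_i)$ and $g_i=p_i^{-1}$.

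\begin{proposition}\label{prop_functional}
There are arbitrarily small $Q_1,Q_2\in\mathcal E$, positive on $(0,\infty)$, such that
\begin{equation}\label{eq_functional}
Q_1-Q_1\circ g_1=Q_2-Q_2\circ g_2.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm_plane}, assuming Proposition \ref{prop_functional}]
Equation \eqref{eq_functional} can be written as
\begin{equation}\label{eq_lengths}
G_1(x-p_2(x))+G_1(p_1(x)-x)=G_1(x-g_1(x))+G_1(g_2(x)-x).
\end{equation}
Each $p_i$ is a translation on $[3,\infty)$. Keep the part of its graph where $x+y\leq8$, and complete it by the reflection $(x,y)\mapsto(8-y,8-x)$. We obtain homeomorphisms $p_i$ of $[0,8]$ which are $C^{1,1}$-close to the identity, and whose inverses satisfy $p_i(8-x)=8-g_i(x)$. The substitution $x\mapsto8-x$ interchanges the two sides of \eqref{eq_lengths}, so this equation holds on all of $[0,8]$.

For $j\in\Z/4\Z$ and $x\in[0,8]$, let $L_j(x)$ be the line tangent to $\B_2$ at the angle $j\pi/2+x/8$. The lines $L_j(x)$ and $L_{j+1}(y)$ meet at distance $1+G_1(y-x)/8$ from both points of tangency. For $f\in\{p_1,g_2\}$ consider the arcs
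\[\mathcal C_j(f)=\{L_j(x)\cap L_{j+1}(f(x)):x\in[0,8]\}.\]
They are $C^{1,1}$-close to four disjoint arcs of the circle of radius $\sqrt2$, and have the same endpoints as these.

Let $C_1$ be bounded by $\mathcal C_j(p_1)$ for even $j$, by $\mathcal C_j(g_2)$ for odd $j$, and by the four segments closing the gaps. Define $C_2$ in the same way with the parities interchanged. For small $Q_i$ both are origin-symmetric convex bodies with $\B_2$ in their interiors. They are different because $g_2<\id<p_1$ on $(0,8)$.

The two chords on $L_j(x)$ have lengths $2$ plus one eighth of the two sides of \eqref{eq_lengths}, so they are equal. Every other tangent line leaves both bodies through the common segments. This proves \eqref{eq_equal}.

Finally, in both bodies replace one pair of opposite segments by a symmetric pair of nearby convex broken lines, each with two sides of different lengths. This preserves all the properties above. A congruence between the new bodies must fix the origin and preserve the pair of broken lines, so it is $\pm\id$. That is impossible, since $C_1\neq C_2=-C_2$.
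\end{proof}

\subsection{An approximate solution}
Fix a smooth function $u$, positive on $(0,\infty)$, equal to $x$ on $[0,1]$ and constant on $[2,\infty)$. Take
\[\bar Q_1=\e u,\qquad\bar Q_2=\e u+\sum_{j=2}^5\e^ju_j.\]
Equation \eqref{eq_functional} holds up to order $\e^2$. At order $\e^{j+1}$ it reads $(uu_j)'=r_j$, where $r_j$ is a smooth function determined by the previous terms. We have $r_j=0$ on $[2,\infty)$. Also $r_j(0)=0$, because both sides of \eqref{eq_functional} vanish at $0$ for any truncation. So $u_j=u^{-1}\int_0^xr_j$ is smooth, vanishes at $0$, and is constant on $[2,\infty)$.

With this choice, the difference $E$ of the two sides of \eqref{eq_functional} is supported in $[0,3]$, vanishes at $0$, and satisfies $\|E\|=O(\e^7)$. The first step is $(uu_2)'=-u^2u'/8$, so $u_2=-u^2/24$. The associated maps therefore satisfy
\begin{equation}\label{eq_shifts}
\bar p_1=\id+\e u+O(\e^2),\qquad\bar p_2-\bar p_1=\tfrac1{12}\e^2u^2+O(\e^3).
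\end{equation}

We look for $Q_i=\bar Q_i+\varphi_i$, with $(\varphi_1,\varphi_2)$ in the set $\mathcal B\subseteq\mathcal E^2$ defined by $\|\varphi_i\|\leq\e^3$. For small $\e$, such $Q_i$ are positive on $(0,\infty)$. Put $H_i=\bar Q_i\circ\bar g_i$ and
\[m_i=1-\int_0^1H_i'\big(x+G_i^{-1}(\bar Q_i+t\varphi_i)\big)\,(G_i^{-1})'(\bar Q_i+t\varphi_i)\,dt.\]
Then $m_i\varphi_i=Q_i-H_i\circ p_i$. Define $U_iF=(m_iF)\circ g_i$, so that $U_i\varphi_i=Q_i\circ g_i-\bar Q_i\circ\bar g_i$. Equation \eqref{eq_functional} becomes
\begin{equation}\label{eq_frozen}
(I-U_1)\varphi_1-(I-U_2)\varphi_2=-E.
\end{equation}
The operators $U_i$ depend on $\varphi_i$. When $\varphi_i=0$ one computes $m_i=1/\bar p_i'$. In general
\begin{equation}\label{eq_U}
U_iF=\mu_i\cdot F\circ g_i,\qquad\|g_i-\bar g_i\|+\|\mu_i-\bar g_i'\|=O(\e^3),
\end{equation}
and $\mu_i=1$ on $[3,\infty)$.

\subsection{Solution of the linear equation}
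Say that $F$ \emph{has cost at most $c$} if $F=(I-U_1)\chi_1-(I-U_2)\chi_2$ for some $\chi_i\in\mathcal E$ with $\|\chi_i\|\leq c$. The next lemma uses a cutting and rescaling device in the spirit of Mather's work on commutators \cite{mather}.

\begin{lemma}\label{lem_cost}
For small $\e$, uniformly over $\mathcal B$, every $F\in\mathcal E$ supported in $[0,3]$ has cost $O(\e^{-3}\|F\|)$.
\end{lemma}
\begin{proof}
\emph{Step 1: removing the endpoint.} On $[0,1]$ we have $g_1=(1-\e)x+O(\e^2)$ and $\mu_1=1-\e+O(\e^2)$ in norm, and $0\leq g_1(x)\leq x$. So $U_1$ has norm at most $1-\e/2$ on $C^{1,1}[0,1]$. Hence $(I-U_1)\chi=F$ has a solution on $[0,1]$ with $\chi(0)=0$ and $\|\chi\|\leq2\|F\|/\e$. Multiply $\chi$ by a cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Then $F-(I-U_1)\chi$ is supported in $J=[\frac15,3]$ and has norm $O(\|F\|/\e)$.

It is now enough to prove the following claim and sum a geometric series. \emph{Every $F$ supported in $J$ is the sum of a function of cost $O(\e^{-2}\|F\|)$ and a function supported in $J$ of norm at most $\|F\|/2$.}

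\emph{Step 2: two flows.} By \eqref{eq_shifts} and \eqref{eq_U}, the operators $U_1^{\pm1}$ and $(U_2^{-1}U_1)^{\pm1}$ have the form
\[F\mapsto\big(1+\tau\xi'+O(\tau\e)\big)\cdot F\circ\big(\id+\tau\xi+O(\tau\e)\big).\]
Here $(\tau,\xi)=(\e,\mp u)$ and $(\e^2,\pm u^2/12)$ respectively, and the errors are measured in $\|\cdot\|$. These are Euler steps for the vector field $\xi$. For bounded $t\geq0$, the power of exponent $\lfloor t/\tau\rfloor$ therefore has the form $F\mapsto\mu\cdot F\circ g$, where
\[\|g-\Phi_t\|+\|\mu-\Phi_t'\|=O(\e)\]
and $\Phi_t$ is the flow of $\xi$. This follows from the discrete Gronwall inequality, applied in turn to $g,g',g''$ and to $\log\mu$ and its first two derivatives.

So the pull-back of densities $F\,dx$ by any fixed composition of flows of $u$ and $u^2$ is approximated, in this sense, by a word $w$ of length $O(\e^{-2})$ in the $U_i^{\pm1}$. Its partial products are uniformly bounded in $C^{1,1}$. By telescoping, and since $I-U_i^{-1}=-(I-U_i)U_i^{-1}$, the function $F-wF$ has cost $O(\e^{-2}\|F\|)$, provided the supports stay in $(0,3]$. This will be the case below.

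\emph{Step 3: cutting and rescaling.} Applying a power of $U_1^{-1}$ of exponent $O(1/\e)$, we replace $F$ by a function $F_*$ supported in a fixed compact subinterval of $(0,\frac13)$, with $\|F_*\|\lesssim\|F\|$. We now write densities in the coordinate $y=1/x$. For $y>1$ the two vector fields are $-y\partial_y$ and $-\partial_y$, so they generate dilations and translations.

Fix a smooth $\theta$ supported in $[-1,1]$ with $\sum_j\theta(y-j)=1$, and a small $s>0$. Split $F_*$ into the $O(1/s)$ non-zero pieces $F_j=\theta(y/s-j)F_*$. Near $[2,4]$, the map $a_j(y)=s(y+j-3)$ is a composition of the two flows along a path contained in $\{y>1\}$. Let $w_j$ be the corresponding word. By Step 2 we may replace $F_*$ by $\sum_jw_jF_j$.

If the $w_j$ were the exact pull-backs, this sum would be
\[\theta(y-3)\;s\sum_jF_*\big(s(y+j-3)\big).\]
The Riemann sum here differs from $\int F_*$ by $O(s\|F\|)$, and its first two derivatives in $y$ are also $O(s\|F\|)$.

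Now compare the actual sum with this one, together with two derivatives. The terms containing only $F_*$ or $F_*'$ differ by $O_s(\e\|F\|)$, because these functions are Lipschitz. In either sum, the terms containing $F_*''$ have coefficients $O(s^3)+O_s(\e)$, and there are $O(1/s)$ of them. Let $\Theta$ be the density $\theta(y-3)$ written in the coordinate $x$. It is supported in $[\frac14,\frac12]$, and we have shown that
\[\Big\|\sum_jw_jF_j-\Theta\int F_*\Big\|\leq\big(O(s)+O_s(\e)\big)\|F\|.\]
Choosing first $s$ and then $\e$ small, this is at most $\|F\|/4$. The function on the left is supported in $J$.

\emph{Step 4: the remaining mass.} The function $\chi_0=u^{-1}\int_0^x\Theta$ is smooth and belongs to $\mathcal E$. We have
\[(I-U_1)(\chi_0/\e)=(u\chi_0)'+O(\e)=\Theta+O(\e),\]
with an error supported in $J$. So $\Theta\int F_*$ has cost $O(\|F\|/\e)$, up to a function supported in $J$ of norm $O(\e\|F\|)$. This proves the claim.
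\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_functional}]
The set $\mathcal B$ is convex, and compact for uniform convergence. For $\varphi\in\mathcal B$, let $\mathcal S(\varphi)$ be the set of $\chi\in\mathcal B$ with
\[(I-U_1)\chi_1-(I-U_2)\chi_2=-E,\]
where the $U_i$ are determined by $\varphi$. This set is convex. It is non-empty for small $\e$, since $E$ has cost $O(\e^4)$ by Lemma \ref{lem_cost}. The functions $m_i$ and $g_i$ depend continuously on $\varphi$ in the uniform norm, so $\mathcal S$ has a closed graph.

By the Kakutani--Fan theorem \cite{fan}, a set-valued self-map of a compact convex subset of a normed space, with closed graph and non-empty convex values, has a fixed point. A point $\varphi\in\mathcal S(\varphi)$ solves \eqref{eq_frozen}, and hence \eqref{eq_functional}.
\end{proof}

\section{Concluding Remarks}

Theorems \ref{thm_main} and \ref{thm_plane} answer the question of Barker and Larman in all dimensions. Together with Santal\'o's theorem, they show that constant sections characterize the ball only when $n=2$.

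The set of exceptional areas is not completely described. For $n\neq4$ our construction needs condition \eqref{eq_D2}, and it gives no lower bound for the measure of this set. For $n=4$ we do not know whether the exponent in Theorem \ref{thm_four}(a) is sharp. We leave the following question.

\begin{question}
Is the measure of $(0,T)\setminus\mathbb U$ of order $T^{1/3}$ as $T\to\infty$? Does Theorem \ref{thm_four}(b) hold in every dimension $n\geq3$?
\end{question}

\end{document}
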